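# UNDECIDABILITY OF STABILITY AND ASYMPTOTIC OPTIMALITY IN FIFO QUEUEING NETWORKS

Claude

*Autonomous unpublished manuscript*

We study open multiclass queueing networks with Poisson arrivals, exponential service times and infinite buffers, operating under the first-in–first-out (FIFO) policy. We prove that no algorithm decides whether such a network is stable, which confirms a conjecture of Gamarnik (2002). The result holds for one fixed subcritical network in which only two mean service times vary. We also prove that no algorithm decides whether FIFO is asymptotically optimal in heavy traffic, even among networks with a single bottleneck, where every maximum pressure policy is asymptotically optimal. The proofs rest on the observation that overloaded and critically loaded FIFO stations perform exact arithmetic on fluctuations that lie between the diffusion scale and the fluid scale.

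*Key words and phrases.* Multiclass queueing networks, FIFO, stability, undecidability, heavy traffic, asymptotic optimality, maximum pressure policies.

**1. Introduction.** This paper starts from Dai and Lin (2008), who show that maximum pressure policies asymptotically minimize the workload under complete resource pooling. For a multiclass queueing network, that condition says that there is exactly one bottleneck station. Dai and Lin point out that under FIFO the other stations cannot always be ignored. This leaves a basic question: for which networks does FIFO do as well as a maximum pressure policy? In particular, for which networks is it stable?

We show that neither question has an effective answer. Theorem 1 gives a fixed FIFO network, with two adjustable mean service times, that is transient or positive recurrent according as a given program does or does not halt. Every station is subcritical, and all stations but one carry an arbitrarily small total load. Theorem 2 shows that the asymptotic optimality of FIFO, in the sense of Dai and Lin, is undecidable within the class of networks covered by their theorem.

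Bramson (1994) and Seidman (1994) discovered that subcritical FIFO networks can be unstable, following the priority examples of Lu and Kumar (1991) and Rybko and Stolyar (1992). Dai and Wang (1993) had found FIFO networks for which the proposed Brownian model does not exist. The positive results are sufficient conditions. Networks of Kelly type are stable [Bramson (1996)] and have a heavy traffic limit [Bramson (1998), Williams (1998)]. Chen and Zhang (1997) give further conditions for stability, based on the fluid criterion of Dai (1995). Theorem 1 implies that no effectively checkable collection of sufficient conditions covers all stable networks.

Gamarnik (2002) proved that stability is undecidable for certain generalized priority policies, and conjectured the same for FIFO and for ordinary priority policies. The closest result to ours is that of Gamarnik and Katz (2009), who treat static buffer priorities in deterministic networks with some finite buffers, some zero service times and a prescribed initial state. Gamarnik and Katz (2010) treat the deterministic Skorohod problem, and identify the control of random trajectories over an infinite horizon as the obstacle to a stochastic result. Baeumer and Kresin (2026) prove undecidability of stationarity for a class of Hawkes processes. These reductions do not apply to FIFO networks, in which no job is dropped or overtaken and no queue can shut off a flow.

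Our network works in cycles. One station collects jobs and releases them in a batch of size $n$. The batch starts two flows at times that differ by a random amount of order $\sqrt n$. This difference drives a circuit of FIFO stations, which runs the program for a number of steps of order $\log n$. The data are the deviations of cumulative flows from straight lines. They are much smaller than $n$ and much larger than the noise. If the program halts, they are amplified until they delay the external arrivals, and the next batch is larger. Otherwise the next batch is smaller. The computation restarts with every batch, so it never has to be controlled over an infinite horizon or from an arbitrary state.

Three ingredients are borrowed. Holding jobs at a FIFO station by many quick visits is the device of Bramson (1994). Reductions from counter machines to stability problems go back to Blondel et al. (2001) and Gamarnik (2002). The simulation of a machine by a piecewise linear recursion follows Siegelmann and Sontag (1995). Our network is large and uses probabilistic routing; we make no claim about small networks or reentrant lines.

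Section 2 describes the model and Section 3 states the main results. Section 4 constructs the network. Section 5 derives the main results from an estimate for one cycle, Theorem 3. Section 6 gives probability estimates, Section 7 analyzes the circuit, and Section 8 proves Theorem 3. One lemma is proved in the Appendix.

1.1. *Notation.* Positive parts of vectors are taken by coordinates, $\mathbf 1$ is the vector of ones, and $\|\cdot\|$ is the max norm or the induced matrix norm. We write $a\wedge b$ for the minimum. Constants $C$ and $K$, and those implicit in $O(\cdot)$, may depend on the network but not on $n$, on time or on the initial state. We put
$$\ell=(\log n)^2,\qquad e(t)=\sqrt{\ell(t+\ell)} .$$
For each fixed $a>0$ we have $e(t)\le at+O(\ell)$. The halting set, a recursively enumerable and undecidable set of nonnegative integers, is denoted by $\mathsf{Halt}$.

**2. FIFO queueing networks.** A network has finitely many single-server stations with infinite buffers, and finitely many classes. Each class is served at one station. Jobs arrive to class 1 in a Poisson process of rate $\lambda$. Class $k$ service times are exponential with mean $m_k>0$. After service, a class $k$ job enters class $l$ with probability $P_{kl}$ and leaves the network with the remaining probability. The powers of $P$ tend to zero, and all primitives are independent.

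Under FIFO, each station serves jobs in the order of their arrival there, without idling. A job routed back to the same station joins the end of the queue. The *traffic intensity* of a station is the sum of $\lambda_km_k$ over its classes, where $(\lambda_k)$ solves the traffic equations.

The ordered lists of classes present at the stations form a Markov chain with countably many states. Every state leads to the empty state. The network is *stable* if the empty state is positive recurrent, and *transient* if the empty state is transient.

Let $Z_k(t)$ be the number of class $k$ jobs, $|Z(t)|$ the total number of jobs, and $T_k(t)$ the time spent serving class $k$ in $[0,t]$. The *backlog* $W_S(t)$ of station $S$ is the time it needs to finish the current services of all jobs now in its queue.

**3. Asymptotic optimality and the main results.**

THEOREM 1. *For every $\delta>0$ there is a family of FIFO networks $\mathcal N(\theta)$, $0\le\theta\le1$, with the following properties.*

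(a) *The stations, classes, routing probabilities and arrival rate do not depend on $\theta$. Neither do the mean service times, except for two at one station, which are affine in $\theta$. All constants involved are rational.*

(b) *One station has traffic intensity $\rho<1$. The traffic intensities of the others sum to less than $\delta$.*

(c) *$\mathcal N(2^{-i})$ is stable if $i\notin\mathsf{Halt}$ and transient if $i\in\mathsf{Halt}$.*

*In particular, stability of subcritical FIFO networks with rational data is undecidable.*

By (c), the stable networks are not even recursively enumerable. Hence no system of mechanically checkable certificates, whether based on Lyapunov functions, fluid models or anything else, establishes the stability of exactly the stable FIFO networks.

For $r=1,2,\dots$, let $\mathcal N^r(\theta)$ be obtained by sending every job that leaves $\mathcal N(\theta)$ through one terminal station. Its service times are exponential with mean $\rho^r/\lambda$, where $\rho^r=1-(1-\rho)/(2r)$. The networks start empty and share their primitives. The terminal station is the unique bottleneck, and the diffusion-scaled workload of Dai and Lin (2008) is
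$$\widehat W^r(t)=\frac{\rho^r}{\lambda}\,\frac{|Z^r(r^2t)|}{r}.$$

Following their Definitions 3 and 5, a policy is *asymptotically efficient* if almost surely $T^r(r^2t)/r^2\to x^*t$ for all $t$, where $x^*$ is the limiting vector of nominal class loads. Such a policy $\pi^*$ is *asymptotically optimal for workload* if
$$\limsup_{r\to\infty}\mathbb P(\widehat W^r_{\pi^*}(t)>w)\le\liminf_{r\to\infty}\mathbb P(\widehat W^r_{\pi}(t)>w)$$
for all $t,w>0$ and every asymptotically efficient $\pi$.

THEOREM 2. *For each $i$, every maximum pressure policy is asymptotically optimal for workload in the sequence $\mathcal N^r(2^{-i})$. If $i\notin\mathsf{Halt}$, so is FIFO. If $i\in\mathsf{Halt}$, FIFO is not asymptotically efficient.*

**4. The network.**

4.1. *A universal recursion.* The following lemma is proved in the Appendix.

LEMMA 1. *There are a rational $d\times d$ matrix $M$, rational numbers $b_2,\dots,b_d$ and a coordinate $*$ with the following property. Let $b=(\theta,b_2,\dots,b_d)'$ with $\theta=2^{-i}$, and let*
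$$\xi_0=0,\qquad \xi_{k+1}=(M\xi_k+b)^+ .$$
*Then $\xi_k\in[0,1]^d$ for all $k$. If $i\notin\mathsf{Halt}$, then $\xi_{k,*}=0$ for all $k$. If $i\in\mathsf{Halt}$, then $\xi_{k,*}=1$ for all large $k$.*

Fix an integer $\Lambda\ge2+2\|M\|+\max_\theta\|b\|$, and set
$$g=100d\Lambda,\qquad Q=g^4,\qquad Q'=Q/100,\qquad \beta=1/(4g\Lambda).$$

4.2. *Components.* A *stream* is a flow of jobs with an assigned *nominal rate* $\nu>0$. Given a time origin, let $A(t)$ be the number of its jobs in $(0,t]$ divided by $\nu$, interpolated so as to be continuous. The *lag* of the stream is $x(t)=t-A(t)$. We use the same letter for a stream and its lag.

A stream that is needed in several places is split among them at random with equal probabilities, and its nominal rate is divided accordingly. A convex combination of streams is formed by thinning them until their nominal rates are proportional to the weights, and then merging them. Discarded jobs leave the network. These operations only specify routing probabilities.

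A *ratchet* is a single-class station whose service rate equals the nominal rate of its input. Its output has the same nominal rate.

A *mixer* $\operatorname{mix}(x_0{:}\,w_0,\ x_1{:}\,w_1,\dots)$ is a FIFO station with one class for each input stream. Input $j$, of nominal rate $\nu_j$, has mean service time $w_j/\nu_j$. The sum $q=\sum_jw_j$ is the *dilation*. The first input is the *carrier*. After service its jobs form the output, with nominal rate $\nu_0/q$. The other jobs leave the network.

Two streams enter the circuit from outside: the *supply* $\mathsf s$, of nominal rate $1/512$, and the *seed* $x^{\circ}$, of nominal rate $1/128$. An *inverter* with input $x$, dilation $q\ge2$ and weight $w\le q/4$ is the station $\operatorname{mix}(\mathsf s{:}\,q-w,\ x{:}\,w)$.

A *block*
$$\sum_{j=1}^Ja_j\,x_j[q_j]$$
is defined when each $q_j\ge4$ is the square of a rational and $0<16J|a_j|\le q_j$. If $a_j<0$, the stream $x_j$ is fed to an inverter of dilation $q_j$ and weight $J|a_j|$. If $a_j>0$, it is fed to two inverters in series, both of dilation $\sqrt{q_j}$, with weights $4Ja_j/\sqrt{q_j}$ and then $\sqrt{q_j}/4$. The output of the block is the combination of the $J$ results with equal weights. We shall see that its lag at time $t$ is $\sum_ja_jx_j(u_j)$, up to noise, with $u_j$ close to $t/q_j$.

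4.3. *The circuit.* The *computing part* consists of the following blocks and ratchets. The streams $z$ and $H$ have $d$ coordinates, and terms with zero coefficient are omitted.
$$c=g\,c[Q]-\varepsilon x^{\circ}[4]+2\varepsilon x^{\circ}[16]-\varepsilon x^{\circ}[64],\qquad \bar c=\operatorname{ratchet}(c),\tag{4.1}$$
$$z=g\mathbf 1\,c[Q]-g(\mathbf 1-\beta b)\,\bar c[Q']+(I+gM)H[Q']-gM\,H[QQ'],\qquad H=\operatorname{ratchet}(z),\tag{4.2}$$
$$\zeta=\frac{\beta}{2g}\,\bar c[Q]-H_*[Q].\tag{4.3}$$

To specify $\varepsilon$, choose $\omega\in(1/2,1)$ such that
$$\frac q4\Big(\frac3{2q}\Big)^{\omega}\le\frac12\tag{4.4}$$
for each of the finitely many inverter dilations $q$. This is possible because the left side is $3/8$ at $\omega=1$. Then take a rational $\varepsilon>0$ with $8\varepsilon/(1-2^{\omega-1})\le10^{-3}$. All the blocks satisfy the restriction on coefficients.

The *alarm* consists of
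$$y=\operatorname{mix}(\mathsf s{:}\,2,\ x^{\circ}{:}\,4,\ \zeta{:}\,2),\qquad v=\tfrac23y_3+\tfrac13y,\qquad R=\operatorname{ratchet}(v),$$
$$y_1=\operatorname{mix}(\mathsf s{:}\,2,\ R{:}\,198),\quad y_2=\operatorname{mix}(y_1{:}\,2,\ R{:}\,198),\quad y_3=\operatorname{mix}(\mathsf s{:}\,2,\ y_2{:}\,198).$$
One share of $y_1$ is the *output* of the circuit. Its nominal rate is denoted by $\nu_{\rm out}$.

The nominal rate of a mixer's output is determined by that of its carrier, so these definitions are not circular. Signals travel around loops, but no job visits a class twice. The parameter $\theta$ occurs in a single negative coefficient in (4.2), and hence only in the two mean service times of one inverter.

4.4. *The remaining stations.* We call $D$ the *door*, $B$ the *batching station*, and $G_1,G_2$ the *gates*.

| Station | Class | Mean | Next |
|---|---|---|---|
| $D$ | 1 (external arrivals) | $1$ | class 2 |
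| $D$ | reference | $8\times0.99898$ | exit |
| $D$ | circuit output | $0.001/\nu_{\rm out}$ | exit |
| $B$ | 2 | $\rho/\lambda-p$ | class 3 |
| $B$ | 3 | $p^2$ | class 3 w.p. $1-p$; $U$ or $V$ w.p. $p/2$ each |
| $U$ | single | $1/L$ | blocker at $G_1$ or $G_2$ w.p. $1/2$ each |
| $V$ | single | $4$ | payload at $G_1$ or $G_2$ w.p. $1/4$ each; reference w.p. $1/2$ |
| $G_j$ | blocker | $4$ | exit |
| $G_j$ | payload | $1$ | $S_j$ |
| $S_1,S_2$ | single | $128$ | $S_0$ or the seed w.p. $1/2$ each |
| $S_0$ | single | $512$ | the supply |

Let $\mathcal M$ consist of $S_0,S_1,S_2$ and the circuit. The rational parameters are chosen in the following order, uniformly in $\theta$.

1. Let $m_\circ$ bound the sum of the means of the classes in $\mathcal M$ and of the output class. Choose $L\ge100$ so that $\kappa=1/(32L+1)$ satisfies $\kappa m_\circ\le10^{-4}$.
2. Let $m_*$ bound the sum of the means of all classes outside $B$. Choose $\lambda$ with $\lambda m_*<\delta\wedge10^{-8}$, and put $\rho=1-10^{-6}\lambda$.
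3. Choose $p>0$ small enough for Theorem 3 below.

A job requires mean total service $\rho/\lambda$ at $B$, and it visits every class outside $B$ at most once. Parts (a) and (b) of Theorem 1 follow. The circuit is overloaded only while it is being fed from a batch. Its long-run load is tiny.

**5. An outline of the proofs.** Call a state *clean* if all jobs are at $B$, in any order. Its *size* is
$$n=Z_3+Z_2/(1-\rho).$$
Start from a nonempty clean state and let $\sigma$ be the first time that $B$ is empty. The *cycle* ends at the first time $\tau\ge\sigma\wedge(2n/\lambda)$ at which the state is clean. From the empty state, it ends at the first clean time after the first arrival. Let $n'$ be the size at time $\tau$.

THEOREM 3. *If $p$ is small enough, then the following holds for every $\theta=2^{-i}$. From any clean state of size $n$, with probability $1-O(n^{-1/10})$, we have $\tau\le Cn$ and*
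$$n'\le n/3\quad\text{if }i\notin\mathsf{Halt},\qquad\qquad n'\ge2n\quad\text{if }i\in\mathsf{Halt}.$$

Theorem 3 is proved in Section 8. We now deduce the main results from it.

PROOF OF THEOREM 1. While the state is not clean, some server outside $B$ is working. Thus $\tau-\sigma\wedge(2n/\lambda)$ is dominated by the busy period of an $M/G/1$ queue, started with the jobs then present, in which a service time is the sum of one service time of each class outside $B$. This queue has load at most $\lambda m_*<1$, and its service times have all moments. Therefore
$$\mathbb E\Big[\tau^j+\sup_{t\le\tau}|Z(t)|^j\Big]\le C_j(1+n)^j,\qquad j\ge1.\tag{5.1}$$

Let $i\notin\mathsf{Halt}$. Theorem 3, (5.1) and the Cauchy–Schwarz inequality give
$$\mathbb E(n')^j\le n^j/2+C,\qquad j=1,3.\tag{5.2}$$
Take $j=1$ in (5.1) and (5.2). Foster's argument for the sequence of cycles shows that the mean return time to a finite set of clean states is finite. Every state leads to the empty state, so the network is stable.

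Let $i\in\mathsf{Halt}$. Clean states of arbitrarily large size $n$ can be reached from the empty state. From such a state, the conclusion of Theorem 3 holds in all later cycles with probability at least $1-C\sum_k(2^kn)^{-1/10}$, which is positive for large $n$. On this event the network never empties, so it is transient. On the same event, the time elapsed at the end of a cycle is at most a constant times the current size. Hence
$$\mathbb P\Big(\limsup_{t\to\infty}|Z(t)|/t>0\Big)>0.\qquad\square\tag{5.3}$$

PROOF OF THEOREM 2. The traffic equations determine the processing plan uniquely, and $r(\rho^r-1)$ is constant. Every class has positive flow and the bottleneck is unique. By complementary slackness, the dual solution is unique and gives every buffer the weight $\rho^r/\lambda$. The same holds in the limit network. Service times are exponential and the networks start empty. Thus Assumptions 1–4 of Dai and Lin (2008) hold. Multiclass queueing networks satisfy their EAA condition [Dai and Lin (2005), Section 6]. Their Theorem 2 then gives the first assertion.

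Under FIFO, the stations of $\mathcal N(\theta)$ evolve in the same way for every $r$. Write $Z$ for their queue lengths. Asymptotic efficiency would imply $T_k(t)/t\to x_k^*$ for these classes, and so $Z(t)/t\to0$ almost surely. By (5.3), this fails if $i\in\mathsf{Halt}$.

Let $i\notin\mathsf{Halt}$. The ergodic theorem gives asymptotic efficiency at the stations of $\mathcal N(\theta)$. It also shows that the terminal station receives jobs at rate $\lambda$, which gives efficiency there.

By (5.1) and (5.2), the maxima of $|Z|$ over the successive cycles have uniformly bounded third moments. Each cycle contains a transition or lasts at least $2/\lambda$, so $O(r^2)$ cycles begin by time $r^2t$, with probability tending to one. A union bound gives $r^{-1}\sup_{s\le r^2t}|Z(s)|\to0$ in probability.

Let $Q^r$ be the $M/M/1$ queue obtained by sending the external arrivals directly to the terminal station. Under every policy, $|Z^r|\ge Q^r$. Under FIFO, the input to the terminal station differs from the external arrivals by $o(r)$, uniformly on $[0,r^2t]$. By the single-server heavy traffic theorem [Iglehart and Whitt (1970)], $|Z^r(r^2\cdot)|/r$ and $Q^r(r^2\cdot)/r$ converge in distribution to the same reflecting Brownian motion. Its law at any $t>0$ is continuous, so FIFO is asymptotically optimal. □

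**6. Probability estimates.** Fix a clean initial state of large size $n$. Let $N_{kl}(s,t]$ count the class $k$ service completions in $(s,t]$ that are routed to $l$, where $l$ may be the exit. Let $\mathcal G$ be the event that
$$\Big|N_{kl}(s,t]-\frac{P_{kl}}{m_k}\big(T_k(t)-T_k(s)\big)\Big|\le e(t-s)\tag{6.1}$$
for all $k,l$ and $0\le s\le t\le n^2$, and that the number of external arrivals in each such interval is within $e(t-s)$ of $\lambda(t-s)$.

For a set $\mathcal S$ of stations, give each job in $\mathcal S$ a weight equal to the expected service it will receive before it next leaves $\mathcal S$. Let $\Phi_{\mathcal S}(t)$ be the total weight in $\mathcal S$, and $I_{\mathcal S}(s,t]$ the total weight that enters in $(s,t]$.

LEMMA 2. *We have $\mathbb P(\mathcal G^c)=O(1/n)$. On $\mathcal G$ the following hold at times of order $n$.*

(a) *If $n_k$ class $k$ jobs join a station in $(s,t]$, their service times sum to $\sum_km_kn_k+O(e(t-s))$. Also $W_S(t)=\sum_{k\text{ at }S}m_kZ_k(t)+O(e(n))$.*

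(b) *$\Phi_{\mathcal S}(t)-\Phi_{\mathcal S}(s)$ equals $I_{\mathcal S}(s,t]$ minus the total busy time of $\mathcal S$ in $(s,t]$, up to $O(e(t-s))$.*

(c) *Suppose that $I_{\mathcal S}(s,t]\le a(t-s)+O(e(t-s))$ within $[t_1,t_2]$, where $a<1$. Then $\mathcal S$ holds $O(\ell)$ jobs throughout $[t_1+2\Phi_{\mathcal S}(t_1)/(1-a),\,t_2]$.*

PROOF. The differences in (6.1) are increments of compensated counting processes with bounded intensities. Bernstein's inequality bounds the probability of a deviation $e(t-s)/10$ by $2\exp(-\ell/C)$. A union bound over integer $s,t$, and monotonicity between integers, give the first assertion.

By FIFO, the jobs that join $S$ in $(s,t]$ are exactly those served in $(s+W_S(s),\,t+W_S(t)]$. Let $h$ be the length of this interval. By (6.1), their service times sum to $\sum m_kn_k+O(e(h))$. Since $n_k=O(t-s+\ell)$, it follows that $h=O(t-s+\ell)$. This proves the first part of (a). For the second, apply (6.1) on $(t,\,t+W_S(t)]$.

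Part (b) is a linear combination of the estimates (6.1). For (c), let $s$ be the last time in $[t_1,t]$ at which $\mathcal S$ is empty, or $t_1$ if there is none. Then (b) gives $\Phi_{\mathcal S}(t)\le\Phi_{\mathcal S}(s)-\frac12(1-a)(t-s)+O(\ell)$. □

From now on we work on $\mathcal G$ and take $n$ large. Apart from one estimate in Section 8.2, the remaining arguments are deterministic.

**7. The circuit.** In this section the time origin is any time of order $n$, and $0\le t\le2n$.

PROPOSITION 1. *Suppose that the circuit holds $O(\ell)$ jobs at the origin and that*
$$\mathsf s(t)=O(e(t)),\qquad x^{\circ}(t)=\kappa_1(t\wedge\Delta)+O(e(t)),\tag{7.1}$$
*where $0.49\le\kappa_1\le0.5$ and $n^{0.4}\le\Delta\le n^{0.6}$. If $i\notin\mathsf{Halt}$, then $y_1(t)=O(e(t))$. If $i\in\mathsf{Halt}$, then $y_1(n/2)\le-0.05\,(n/2)$.*

We assume these hypotheses throughout the section. All lags are $O(\ell)$ for $t\le K\ell$, so we need only consider $t\ge K\ell$, with $K$ a large constant.

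7.1. *Arithmetic on lags.* By (6.1), splitting a stream preserves its lag, and a convex combination of streams has the same combination of lags. Both statements hold up to $O(e(t))$.

LEMMA 3. (a) *A ratchet with input $x$ has output lag $\sup_{s\le t}x(s)+O(e(t))$.*

(b) *Consider a mixer with $w_0\ge3/2$ whose carrier has lag at most $O(e(t))$. For each $t\ge K\ell$ there is $u\in[t/C,\,3t/4]$ such that*
$$\sum_jw_jA_j(u)=t+O(e(t)),\qquad A_{\rm out}(t)=qA_0(u)+O(e(t)).\tag{7.2}$$

(c) *If the carrier is the supply, one may take $u=(t-x_{\rm out}(t))/q$, and*
$$x_{\rm out}(t)=-\sum_{j\ge1}w_jx_j(u)+O(e(t)).\tag{7.3}$$

PROOF. Up to $O(e(t))$, the output lag of a ratchet is its cumulative idle time, and the work it has received by time $s\le t$ is $s-x(s)$. Part (a) is therefore the reflection formula for the idle time.

The mixer receives at least $3t/2-O(e(t))$ units of work by time $t$, so its total idle time is $O(\ell)$. Let $u$ be the arrival time of the last job to have left by time $t$. By FIFO, the jobs that have left are those that arrived by time $u$. Lemma 2(a) gives the first equation in (7.2), and counting carrier jobs gives the second. The bounds on $u$ follow from the first equation, because all flow rates are bounded.

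For (c), we have $A_0(u)=u+O(e(t))$, so $u=A_{\rm out}(t)/q+O(e(t))$. Moving $u$ by $O(e(t))$ changes each $A_j(u)$ by $O(e(t))$. Subtracting the two equations in (7.2) gives (7.3). □

LEMMA 4. *The output lag of a block is $\sum_ja_jx_j(u_j(t))+O(e(t))$, where each $u_j$ is continuous and*
$$0.99\le q_ju_j(t)/t\le1.01,\qquad t\ge K\ell.\tag{7.4}$$
*For the term $g\,c[Q]$ in (4.1), the iterates of the corresponding function $u$ satisfy*
$$0.99\le Q^ku^k(t)/t\le1.01\qquad\text{whenever }u^k(t)\ge\Delta.\tag{7.5}$$

PROOF. The formula follows by applying (7.3) once or twice to each term. It remains to bound the times.

Let $X(t)$ be the largest absolute lag on $[0,t]$ of any stream produced in the computing part. An inverter has $w_0\ge3q/4$, so $u\le3t/(2q)$ by (7.2). Inverters fed by the seed have weight at most $8\varepsilon$. Lemma 3 gives
$$X(t)\le\max_q\frac q4X\Big(\frac{3t}{2q}\Big)+4\varepsilon(t\wedge\Delta)+O(e(t)).$$
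The function $\chi(t)=t\wedge(\Delta^{1-\omega}t^\omega)$ satisfies $\chi(at)\le a^\omega\chi(t)$ for $a\le1$. Also $e(t)\le2\ell^{1-\omega}t^\omega$ for $t\ge\ell$. By (4.4) and induction on $t$,
$$\frac{X(t)}t\le\eta(t):=C\Big(\frac\ell t\Big)^{1-\omega}+8\varepsilon\Big(1\wedge\frac\Delta t\Big)^{1-\omega},\qquad t\ge\ell.$$

By Lemma 3(c), $q_ju_j(t)/t$ is a product of at most two factors, each within $\eta(u_j(t))$ of 1. For large $K$ we have $\eta(u_j(t))\le1/400$, which gives (7.4). For large $n$ we have $\sum_{j\ge0}\eta(2^j\Delta)\le1/400$, which gives (7.5). □

7.2. *The clock.* A block computes exact values at inexact times. The stream $c$ supplies pulses that make the errors in timing harmless. Put
$$I_k=[2Q^k\Delta,\ 100Q^k\Delta],\qquad k\ge0.$$

LEMMA 5. *There is a number $\gamma\ge\varepsilon\Delta/4$ such that the following hold up to errors $O(e(t))$.*

(a) *Outside the intervals $I_k$, $c(t)\le0$. On $I_k$, $c(t)\le g^k\gamma$, with equality somewhere if $I_k\subset[0,2n]$.*

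(b) *The lag $\bar c$ is nondecreasing. It is $0$ before $I_0$ and $g^k\gamma$ between $I_k$ and $I_{k+1}$.*

PROOF. By Lemma 4, $c(t)=g\,c(u(t))+\pi(t)+O(e(t))$, where
$$\pi(t)=\varepsilon\kappa_1\big[-(u_1\wedge\Delta)+2(u_2\wedge\Delta)-(u_3\wedge\Delta)\big]$$
and $u_1,u_2,u_3$ are within one percent of $t/4,\ t/16,\ t/64$. Consequently
$$\pi\le0\text{ on }[K\ell,4\Delta],\quad \pi=0\text{ on }[65\Delta,2n],\quad \pi(16\Delta)\ge0.35\varepsilon\Delta,\quad|\pi(t)|\le\varepsilon t/4.$$
Iterate the equation until the time falls below $K\ell$. The errors decrease geometrically, because $g\sqrt{1.01/Q}<1/2$. Thus
$$c(t)=\sum_jg^j\pi(u^j(t))+O(e(t)).\tag{7.6}$$
A term can be positive only if $u^j(t)\in[4\Delta,65\Delta]$, and then $t\in I_j$ by (7.5). This proves the first claim in (a).

Let $\gamma$ be the maximum of $c$ on $[4\Delta,65\Delta]$. Evaluating (7.6) at $16\Delta$ gives $\gamma\ge\varepsilon\Delta/4$. On the rest of $[0,102\Delta]$ we have $c\le O(e(\Delta))$. For $t\in I_k$, iterating $k$ times gives $c(t)=g^kc(u^k(t))+O(e(t))$. By continuity and (7.5), the image $u^k(I_k)$ contains $[4\Delta,65\Delta]$ and lies in $[0,102\Delta]$. This proves (a). Part (b) follows from Lemma 3(a). □

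7.3. *The memory.* Put
$$I_k'=[1.9Q^k\Delta,\ 102Q^k\Delta],\qquad h_k=\beta\gamma\sum_{j=1}^kg^j\xi_j,$$
with $h_k=0$ for $k\le0$. Then $h_k\ge0$ and $\|h_k\|\le2\beta\gamma g^k$.

LEMMA 6. *Up to an error $O(e(t))$, the vector $H(t)$ is $0$ before $I_1'$. For $k\ge1$, it lies between $h_{k-1}$ and $h_k$ on $I'_k$, and equals $h_k$ between $I'_k$ and $I'_{k+1}$.*

PROOF. We show by induction on time that the error is at most $K_1e(t)$, for a large constant $K_1$. In (4.2), $z(s)$ depends on $H$ only at times at most $2s/Q'$, through coefficients of total norm at most $g\Lambda$. For $s\ge K\ell$, the earlier errors therefore contribute at most
$$g\Lambda K_1e(2s/Q')\le g\Lambda\sqrt{3/Q'}\,K_1e(s)\le\tfrac12K_1e(s).$$
All other errors in $z$, and in $H(t)=\sup_{s\le t}z(s)$, are $O(e(t))$ with a constant independent of $K_1$. Hence the induction closes for large $K_1$, provided that the statement propagates when errors are ignored. We check this in three cases.

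*Before $I'_1$.* The term in $c$ is read before $I_0$ and is nonpositive. So is the term in $\bar c$, and the terms in $H$ vanish. Thus $z\le0$ and $H=0$.

*On $I'_{k+1}$, $k\ge0$.* The terms $\bar c[Q']$ and $H[Q']$ are read in $[188Q^k\Delta,\ 10302Q^k\Delta]$, where they equal $g^k\gamma$ and $h_k$. Similarly $H[QQ']$ equals $h_{k-1}$. Only $c[Q]$ varies. Its reading time sweeps through all of $I_k$ and meets no other $I_j$, so its maximum is $g^k\gamma$. The coordinatewise maximum of $z$ over $I'_{k+1}$ is therefore
$$g^{k+1}\gamma\mathbf 1-g^{k+1}\gamma(\mathbf 1-\beta b)+h_k+gM(h_k-h_{k-1})=h_k+\beta\gamma g^{k+1}(M\xi_k+b).$$
The ratchets move from $h_k$ to the larger of $h_k$ and this vector, which is $h_{k+1}$.

*Between $I_k'$ and $I'_{k+1}$, $k\ge1$.* The term in $c$ is nonpositive, the value of $\bar c$ that is read is at least $g^{k-1}\gamma$, and the values of $H$ that are read lie between $0$ and $h_k$. Each coordinate of $z$ is at most
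$$-g^k\gamma(1-\beta\Lambda)+2g\Lambda\beta\gamma g^k<0,$$
so $H$ does not move. □

The size of the signals at time $t$ is measured by
$$\psi(t)=t\wedge(\Delta^{3/4}t^{1/4}).$$
Since $\Delta\ge n^{0.4}$, we have $e(t)=o(\psi(t))$ uniformly on $[\Delta,2n]$. By (7.3),
$$y(t)=-4x^{\circ}(u)-2\zeta(u)+O(e(t)),\qquad u\ge t/C.$$

If $i\notin\mathsf{Halt}$, then $H_*=O(e)$. Using (7.1) when $t$ is of order $\Delta$, and Lemma 5(b) for larger $t$, we obtain
$$y(t)\le-\psi(t)/C,\qquad \Delta\le t\le2n.\tag{7.7}$$

If $i\in\mathsf{Halt}$, then $h_{k,*}\ge\beta\gamma g^k$ for all large $k$. Let $k$ be the last index for which $I_k'$ has ended when $H_*$ is read in (4.3). The value of $\bar c$ that is read is at most $g^{k+1}\gamma+O(e)$, so $\zeta\le-\beta\gamma g^k/2+O(e)$. As $x^{\circ}\le\Delta/2+O(e)$, there is a constant $K_2\ge5$, depending on the halting time, such that
$$y(t)\ge\Delta,\qquad K_2\Delta\le t\le2n.\tag{7.8}$$

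7.4. *Proof of Proposition 1.* For a stream $x$, write $\tilde x(t)=A(t)/t=1-x(t)/t$. By (7.2), a mixer satisfies
$$\tilde x_{\rm out}(t)=\frac{q\,\tilde x_0(u)}{\sum_jw_j\tilde x_j(u)}+O(e(t)/t).\tag{7.9}$$
Up to the same error, $0\le\tilde R\le1$ and therefore $\tilde y_1\ge1$. So Lemma 3(b) also applies to $y_2$. Three applications of (7.9) give
$$\tilde v(t)=\tfrac23F\big(\tilde R(u),\tilde R(u')\big)+\tfrac13\tilde y(t)+O(e(t)/t),\qquad u,u'\in[t/C_1,\,3t/4],\tag{7.10}$$
where $C_1$ is a constant and
$$F(a,a')=\frac f{0.01f+0.99},\qquad f=0.01+0.99a'(0.01+0.99a).$$
On $[0,1]^2$ the function $F$ is Lipschitz and increasing, and direct calculation gives
$$aa'\le F(a,a')\le1,\qquad F(1-\alpha,1-\alpha)\le1-1.9\alpha\quad(0\le\alpha\le1/20).\tag{7.11}$$

*The case $i\notin\mathsf{Halt}$.* We first show that the seed removes the effect of the initial content. On $[K\ell,\Delta]$, (7.1) and (7.9) give $\tilde y\ge1.32$. Suppose that $\tilde R\ge a$ on $[t_1,\Delta]$, where $t_1\ge K\ell$ and $0\le a\le1$. Then on $[C_1t_1,\Delta]$,
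$$\tilde v\ge\tfrac23a^2+0.43\ge a+0.05 .$$
Since $v(s)\le s$ at earlier times, Lemma 3(a) gives $\tilde R\ge(a+0.04)\wedge0.99$ on $[200C_1t_1,\Delta]$. Start from $a=0$ and repeat this 26 times. We obtain $v<0$ on $[K'\ell,\Delta]$ for a constant $K'$.

Suppose that $v$ has a first zero $t\in[\Delta,2n]$. Up to that time, $R=O(e)$ by Lemma 3(a). Then (7.7), (7.10) and (7.11) give $v(t)\le O(e(t))-\psi(t)/(3C)<0$, a contradiction. Hence $R=O(e)$ throughout, and $y_1=O(e)$ by (7.3).

*The case $i\in\mathsf{Halt}$.* Let $t_*=K_2\Delta$. By (7.8), (7.10) and $F\le1$, we have $R\ge\Delta/4$ on $[t_*,C_1t_*]$. Thus $R(t)\ge\alpha t$ there, with the constant $\alpha=1/(4C_1K_2)\le1/20$.

Suppose that $R(t)\ge\alpha t$ on $[t_*,t']$, where $t'\ge C_1t_*$. Since $y\ge0$ and $e(t)=o(t)$, (7.10) and (7.11) give $R(t)\ge1.2\alpha t$ on $[C_1t_*,\,4t'/3]$. By induction, $R(t)\ge1.2\alpha t$ on $[C_1t_*,2n]$. Repeating this a number of times that does not depend on $n$, we obtain $R(t)\ge t/20$ on $[C\Delta,2n]$. Since $\Delta\le n^{0.6}$, (7.9) yields
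$$\tilde y_1(n/2)\ge\frac1{0.01+0.99\times0.95}-o(1)\ge1.05 .\qquad\square$$

**8. Proof of Theorem 3.** Write $a\lesssim b$ if $a\le b+C\sqrt p\,n$ for all large $n$, where $C$ does not depend on $p$, $\theta$ or the initial state. Write $a\simeq b$ if $a\lesssim b\lesssim a$. Errors $O(e(n))$ are absorbed in this notation. The service rates outside $B$ are bounded uniformly in $p$ and $\theta$. The proof imposes finitely many upper bounds on $p$, none of which depends on $\theta$.

8.1. *The batch.* Say that a job is *released* when it leaves $B$. Let $\sigma_1$ be the first time that $Z_2\le\sqrt p\,n$, or $2n/\lambda$ if that is earlier.

Before $\sigma_1$, the backlog of $B$ is at least $\sqrt p\,n/2$. By FIFO, each job completes at most $C/\sqrt p$ services there by time $\sigma_1$. At most $4n$ jobs are involved, so there are at most $Cn/\sqrt p$ class 3 completions, with $C$ independent of $p$. By (6.1), the number of releases and the time spent on class 3 are both $\lesssim0$.

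All work at the door, other than that of class 1, comes from released jobs. Hence $Z_1\lesssim0$ up to time $\sigma_1$, and
$$Z_2(t)\simeq Z_2(0)+\lambda t-\lambda t/\rho,\qquad t\le\sigma_1.$$
For small $p$, it follows that $\sigma_1<2n/\lambda$ and $\lambda\sigma_1\simeq\rho Z_2(0)/(1-\rho)\le n$. The number of jobs at $B$ at time $\sigma_1$ is therefore
$$\simeq Z_3(0)+Z_2(0)+\lambda\sigma_1\simeq n .$$

At that time $\Phi_B=(\rho/\lambda)Z_2+pZ_3\lesssim0$. In the next $t$ time units, the weight that enters $B$ is $\lesssim\rho t$. Lemma 2(b) gives $\sigma-\sigma_1\lesssim0$, and in particular $\sigma<2n/\lambda$. So almost all of the $n$ jobs are released almost at once.

We now take $\sigma$ as the time origin, and measure $\tau$ from it. At time 0, the station $B$ is empty, $U$ and $V$ hold $\simeq n/2$ jobs each, and the other stations hold $\lesssim0$ jobs. It follows that
$$\text{the number of releases in }(0,t]\text{ is }\lesssim\lambda t.\tag{8.1}$$
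Thus $V$ first empties at a time in $[1.9n,\,2.1n]$, and $U$ first empties at a time $t_U\in[n/(3L),\,n/L]$. Lemma 2(b), applied to all the stations outside $B$, gives
$$1.9n\le\tau\le3m_*n.\tag{8.2}$$

8.2. *The two fronts.* Define
$$\tau_j=t_U+W_{G_j}(t_U)\quad(j=1,2),\qquad \tau_0=\tau_1\wedge\tau_2,\qquad\Delta=|\tau_1-\tau_2|.$$
We verify the hypotheses of Proposition 1 with origin $\tau_0$.

*The gap.* During $[0,t_U]$, each gate receives blockers at rate $L/2$ and payload at rate $1/16$, and hence work at rate $2L+1/16$. So $G_j$ is busy from time $O(\ell)$ until $\tau_j$, and $0.99n\le\tau_j\le1.01n$.

Both gates were empty when the cycle began, and their cumulative work inputs differ by $O(e(n))$. The reflection map is Lipschitz, so $\Delta=O(e(n))\le n^{0.6}$.

For the lower bound, condition on the history up to the stopping time $t_U$, without conditioning on $\mathcal G$. The two backlogs are then independent sums of independent exponential variables. If $G_1$ holds at least $n/8$ blockers, its backlog has a density bounded by $C/\sqrt n$. On $\mathcal G$ it does hold that many. Hence
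$$\mathbb P(\mathcal G\cap\{\Delta<n^{0.4}\})=O(n^{-1/10}),$$
and we discard this event.

*Before the fronts.* After a time $\lesssim0$, the gates have served their initial contents. From then until $\tau_j$, the gate $G_j$ serves jobs that arrived in $[0,t_U]$. By FIFO and Lemma 2(a), in any subinterval $(s,t]$ of this period,
$$\text{the number of payload departures from }G_j\text{ is }\kappa(t-s)+O(e(t-s)).\tag{8.3}$$

We apply Lemma 2(c) three times. Each application starts at a time $\lesssim0$ with a weight $\lesssim0$. Its conclusion therefore holds from a later time $\lesssim0$ until $\tau_0$.

1. The set $\mathcal M$ receives weight at rate at most $2\kappa m_\circ<1$. So it holds $O(\ell)$ jobs.
2. The door then receives work at rate at most $0.99898+2\kappa m_\circ+\lambda<1$. So it holds $O(\ell)$ jobs.
3. The station $B$ then receives weight at rate $\rho<1$. So it holds $O(\ell)$ jobs.

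For small $p$, all three conclusions hold on $[t_U,\tau_0]$. In particular, for $s\le n/2$ there are at most $\lambda s+O(e(s))$ releases in $(t_U,\,t_U+s]$.

*After the fronts.* Since $U$ is empty at $t_U$, each gate receives at most
$$(4\lambda+1/16)s+O(e(s))\le s+O(\ell)$$
units of work in $(t_U,\,t_U+s]$, for $s\le n/2$. The payload that arrives in this interval thus leaves $G_j$ by time $\tau_j+s+O(\ell)$. Consequently $S_j$ receives at least $(t\wedge\frac n2)/16-O(e(t))$ jobs in $(\tau_j,\tau_j+t]$. Its service rate is $1/128$, so it is busy throughout $[\tau_j+O(\ell),\,\tau_j+3n]$.

During $[\tau_0,\tau_0+\Delta]$, the station $S_j$ behind the later gate still has the input (8.3) and holds $O(\ell)$ jobs. For $t\le2n$, the total output of $S_1$ and $S_2$ in $(\tau_0,\tau_0+t]$ is therefore
$$\frac{t+(t-\Delta)^+}{128}+\kappa(t\wedge\Delta)+O(e(t)).$$
Half of this keeps $S_0$ busy from time $\tau_0+O(\ell)$ on, so the supply has lag $O(e(t))$. The other half is the seed, which satisfies (7.1) with $\kappa_1=(1-128\kappa)/2$. Proposition 1 applies.

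8.3. *The door.* Let $W^*=\sup_{0\le t\le\tau}W_D(t)$. The reference class brings work at rate $0.99898$ while $V$ is busy. The output of the circuit brings work at rate $0.001$ when it flows at its nominal rate.

Let $i\in\mathsf{Halt}$. The station $V$ is busy on $[\tau_0,\tau_0+n/2]$. By Proposition 1, the door receives at least $(0.99898+0.00105)\,n/2-o(n)$ units of work in that interval. Hence
$$W^*\ge10^{-5}n.\tag{8.4}$$

Let $i\notin\mathsf{Halt}$. We have seen that $W_D\lesssim0$ until $\tau_0$. By Proposition 1, this remains true until $\tau_0+2n$, because $0.99898+0.001+\lambda<1$.

After that time we use no information about the state of the circuit. The carrier class of $y_1$ cannot be served faster than 100 times the nominal rate of $y_1$. So the output class and class 1 together bring work at rate at most $0.1+\lambda$. The station $V$ has already been empty, so by (8.1) the number of further reference jobs up to time $\tau$ is $\lesssim\lambda\tau$. Using (8.2), we obtain
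$$W^*\lesssim8\lambda\tau\le24\lambda m_*n.\tag{8.5}$$

8.4. *The next batch.* By FIFO, all external arrivals in $(s,\,s+W_D(s)]$ are still at the door at the end of that interval. No job stays there longer than $W^*$. Therefore $\sup_{s\le\tau}Z_1(s)\simeq\lambda W^*$.

The door is empty at time $\tau$, so $Z_1(s)+\lambda(\tau-s)+O(e(n))$ jobs enter class 2 in $(s,\tau]$. Since $B$ is empty at time 0, Lemma 2(b) and the reflection formula give
$$\frac\rho\lambda Z_2(\tau)\simeq\Phi_B(\tau)\simeq\sup_{s\le\tau}\Big[\frac\rho\lambda Z_1(s)-(1-\rho)(\tau-s)\Big].$$
Also $Z_3(\tau)\lesssim\lambda\tau$. As $\lambda/(1-\rho)=10^6$, we conclude that
$$|n'-10^6W^*|\lesssim2\lambda\tau\le6\lambda m_*n .$$

Recall that $\lambda m_*<10^{-8}$. For small $p$, (8.4) gives $n'\ge2n$, and (8.5) gives $n'\le n/3$. The length of the cycle is $O(n)$ by Section 8.1. The discarded events have total probability $O(n^{-1/10})$. □

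## APPENDIX: PROOF OF LEMMA 1

By Minsky (1967), there is a machine with finitely many states and nonnegative integer counters that halts if and only if $i\in\mathsf{Halt}$, when started with $i$ in its first counter and $0$ in the others. Each nonhalting state tests one counter for zero. The outcome selects a transition, which gives the next state and changes each counter by $-1$, $0$ or $1$.

Encode the state by indicators $s_q$, and a counter of value $z_j$ by $c_j=2^{-z_j}$. One step of the machine is computed by four layers of maps of the form $(\text{affine})^+$. Values needed later are copied from layer to layer.

1. Compute $t_j=(2c_j-1)^+$, the indicator that $z_j=0$.
2. Compute the indicator $f$ of each transition. It is $(s_q+t_j-1)^+$ or $(s_q-t_j)^+$.
3. Compute the products $fc_j=(c_j+f-1)^+$.
4. Compute the new $s_q$ as the sum of the indicators of the transitions into $q$. Compute the new $c_j$ as the sum over transitions of $2^{-a}fc_j$, where $a$ is the change that the transition makes to counter $j$.

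Feed the fourth layer back into the first, and update all coordinates simultaneously. A zero layer produces a zero layer, and a halting configuration is followed by zeros after one pass.

To load the initial configuration, add four coordinates with the updates
$$o_1\leftarrow\theta,\qquad o_2\leftarrow o_1,\qquad o_3\leftarrow1,\qquad o_4\leftarrow o_3.$$
Starting from zero, $o_1-o_2$ and $o_3-o_4$ equal $\theta$ and $1$ at time 1, and vanish at all other times. In the fourth layer, add $o_1-o_2$ to the formula for $c_1$. Add $o_3-o_4$ to the formulas for the other $c_j$ and for the indicator of the initial state. Exactly one configuration then circulates, and all values lie in $[0,1]$.

Finally, add the coordinate $*$, which is updated by adding to it the indicator of the halting state. This indicator equals 1 exactly once if the machine halts, and never otherwise. Taking $o_1$ as the first coordinate proves the lemma. □
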